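# The maximal injectivity radius of hyperbolic manifolds of large dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how the radius of the largest ball embedded in a hyperbolic $n$-manifold of finite volume depends on $n$. We show that it is at least $n^{-1/3-o(1)}$. The published lower bounds for closed manifolds decrease exponentially, and the Margulis constant itself is $O(n^{-1/2})$. As a consequence, the smallest simplicial volume of a closed hyperbolic $n$-manifold grows superexponentially, in odd dimensions as well as in even ones.

The proof weights the short closed geodesics by polynomials in their holonomy. In a manifold that is thin everywhere, the twisted Selberg trace formula forces one of these polynomials to take large values, whereas the geometry of the tubes around the geodesics forces it to be small.

## 1. Introduction

Let $M$ be a hyperbolic manifold of dimension $n$ and finite volume. Its *maximal injectivity radius* $\mathsf R(M)$ is the radius of the largest ball embedded in $M$. By the Margulis lemma, it is bounded from below by a positive constant depending only on $n$.

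For surfaces this invariant is well understood. Yamada [Ya] found its infimum in the orientable case. Its maxima were determined by Bavard, DeBlois and Gendulphe (see [Ge2]). In higher dimensions, Gendulphe [Ge1] obtained a positive lower bound independent of $n$ when $M$ has a cusp. For closed manifolds, the bounds of Martin [Ma] and of Friedland and Hersonsky [FH] decrease exponentially with $n$, and give volume bounds of the form $e^{-Cn^2}$. Belolipetsky's survey [Be, §5] describes the gap between such bounds and the expected behaviour. It also contains Kapovich's observation that the Margulis constant of $\mathbf H^n$ is $O(n^{-1/2})$. No estimate of that constant can therefore give the following theorem.

**Theorem 1.1.** *Let $\eta>0$, and let $n$ be large enough in terms of $\eta$. Every hyperbolic $n$-manifold of finite volume satisfies*
$$\mathsf R(M)\ \ge\ n^{-1/3-\eta}.$$
*If $M$ is closed, the points of injectivity radius less than $n^{-1/3-\eta}$ occupy a proportion at most $2^{-n}$ of its volume.*

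In even dimensions the Gauss–Bonnet formula gives a good lower bound for the volume. In odd dimensions there is no such formula, and this is where the next statement is new.

**Theorem 1.2.** *For $\eta$ and $n$ as above, the volume and the simplicial volume of a closed hyperbolic $n$-manifold satisfy*
$$\mathrm{vol}(M)\ge n^{-(5/6+\eta)n},\qquad \|M\|\ge n^{(1/6-\eta)n}.$$

Both theorems come from an estimate of the number of unit balls needed to cover $M$.

**Theorem 1.3.** *Let $0<\eta<10^{-4}$ and let $n$ be large enough. If $M$ is closed and orientable, and $X\subset M$ is a maximal $\frac12$-separated set, then*
$$|X|\ \le\ n^{(1/3+30\eta)n}\ \mathrm{vol}(M)/\mathrm{vol}(\mathbf S^n).$$

We do not expect the exponent $1/3$ to be optimal, and we do not settle the following question.

**Question.** Is $\mathsf R(M)$ bounded from below independently of $n$?

Let us describe the approach. If Theorem 1.3 fails, the identity term of the trace formula is negligible, even after twisting by representations of exponential dimension. The holonomies of the short geodesics then define a measure which is essentially of positive type. We exploit this positivity as in Delsarte's linear programming method. It implies that a certain polynomial $\Phi$ is as large as $\exp(n^{1/2-o(1)})$ on most short geodesics, for a suitable weighting.

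Now $\Phi(\gamma)$ can be large only if the elements commuting with $\gamma$ contribute heavily to the heat trace at some place near the tube of $\gamma$. At such a place there are many independent eigenfunctions of low frequency. Their products give many more, and the trace formula shows that this can happen only rarely.

Several tools are borrowed. The trace formula with non-unitary twists is due to Müller [Mü], and our test functions are Ingham's products [In]. Averaging $\log|1-z^j|$ against a Fejér kernel is the device of Blanksby and Montgomery [BM] in Lehmer's problem. Section 6 combines the count of jets at general points, familiar in algebraic geometry, with propagation of smallness in the manner of [BG] and [DF].

Part 1 deals with the trace formula. In Part 2 we show that places with a large heat trace are rare. In Part 3 we study the tubes and conclude.

# Part 1. Short geodesics and the trace formula

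## 2. Preliminaries

### 2.1. Notation

We fix $\eta$ and take $n$ large. The letters $c,C$ denote positive constants depending at most on $\eta$. We set $\rho=(n-1)/2$ and
$$L=\log n,\quad Q=n^{1/2-\eta},\quad P=\lceil n^{1+3\eta}\rceil,\quad t=n^{-5/3-40\eta},\quad t'=n^{-2\eta}t .$$
Write $M=\Gamma\backslash\mathbf H^n$ with $\Gamma\subset G=\mathsf{SO}_0(n,1)$, and $\upsilon=\mathrm{vol}(M)/\mathrm{vol}(\mathbf S^n)$. Until §8.1 included we argue by contradiction and assume
$$\upsilon\le n^{-(1/3+30\eta)n}|X|. \tag{H}$$

Covering $M$ by the balls $B(x,\frac12)$, $x\in X$, and counting lifts, we get
$$\int_M\#\{\gamma\in\Gamma\ ;\ d(y,\gamma y)\le r\}\,dy\ \le\ |X|\,\mathrm{vol}\,B_{\mathbf H^n}(r+1). \tag{1}$$
By Cheng's comparison theorem applied to the disjoint balls $B(x,\frac14)$, the Laplacian of $M$ has at least $|X|$ eigenvalues below $Cn^2$.

The heat kernel of $\mathbf H^n$ satisfies (see [DGM])
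$$e^{-n^2s-nd^2}\ \le\ (4\pi s)^{n/2}e^{d^2/4s}\,p_s(d)\ \le\ 1. \tag{2}$$

### 2.2. Tubes

An element $\gamma\ne1$ has a length $\ell$ and a holonomy $m\in\mathsf{SO}(n-1)$, with eigenvalues $e^{i\theta_j}$, $|\theta_j|\le\pi$. Its centralizer $Z$ is cyclic, generated by an element of length $\ell_0$. We set
$$a_j=\left|2\sinh\frac{\ell+i\theta_j}2\right|,\qquad w(\gamma)=\frac{\ell_0}{\prod_j a_j}.$$
We say that $\gamma$ is *short* if $\ell\le n^{-4/3-20\eta}$. We denote by $\gamma^\circ$ the matrix $\mathrm{diag}(1,1,m)$.

Split $\mathbf R^{n-1}$ into *blocks*: planes invariant under the holonomy of $Z$, and one fixed line if $n$ is even. A point $z$ at distance $r$ from the axis has coordinates $(\tau,v)\in\mathbf R\times\mathbf R^{n-1}$, where $\tau$ is its projection on the axis and $|v|=\sinh r$. The volume element is $d\tau\,dv$, the metric is at most $\cosh^2r\,d\tau^2+|dv|^2$, and
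$$4\sinh^2\frac{d(z,\gamma z)}2=4\sinh^2\frac\ell2+\sum_j a_j^2v_j^2. \tag{3}$$
We also recall the classical orbital integral
$$\int_{Z\backslash \mathbf H^n}p_s(z,\gamma z)\,dz=w(\gamma)\,(4\pi s)^{-1/2}e^{-\rho^2s-\ell^2/4s}. \tag{4}$$

### 2.3. Test functions

For $\lambda>0$ let
$$\psi_\lambda(x)=\prod_{k=1}^P\left(\frac{\sin(e\lambda x/k)}{e\lambda x/k}\right)^2 .$$
This is the Fourier transform of an even probability density $\varphi_\lambda$ supported in $[-\tau_\lambda,\tau_\lambda]$, where $\tau_\lambda\asymp\lambda L$. We have $\psi_\lambda\ge\frac12$ on $[-c/\lambda,c/\lambda]$. Using the factors with $k\le\lambda|x|$ we find
$$|\psi_\lambda(x+iy)|\le e^{\tau_\lambda|y|}\cdot\begin{cases}Ce^{-2\lambda|x|}&\text{if }\lambda|x|\le P,\\ e^{-2P}(P/\lambda x)^2&\text{otherwise.}\end{cases} \tag{5}$$
By *the strip* we mean $\{|\mathrm{Im}\,r|\le\omega\}$, where $\omega=n^{1+2\eta}$.

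**Lemma 2.1.** *For $n^{4/3}\le\lambda\le n^2$ there is an even smooth function $g_\lambda$, supported in $[-1,1]$, such that:*

1. *$0\le g_\lambda(\ell)\le Ce^{-2\lambda|\ell|}+e^{-2P}$, and $g_\lambda\ge c$ on $[-c/\lambda,c/\lambda]$;*
2. *$\hat g_\lambda\ge0$ on $\mathbf R$; in the strip, $|\hat g_\lambda|\le C/\lambda$, and $\mathrm{Re}\,\hat g_\lambda(r)\ge c/\lambda$ for $|r|\le c\lambda$;*
3. *in the strip, $|\hat g_\lambda(r)|\le e^{-P}(\lambda L^2/|\mathrm{Re}\,r|)^P$ for $|\mathrm{Re}\,r|\ge\lambda L^2$.*

*Proof.* Rescale a fixed even nonnegative bump to $[-1/2P,1/2P]$. Let $b$ be its $2P$-fold convolution, normalized by $b(0)=1$. Then $\hat b\ge0$ on $\mathbf R$ and $|\hat b(r)|\le2e^{|\mathrm{Im}\,r|}(CP/|r|)^{2P}$. Hence $0\le b\le1$, and $b\ge\frac12$ on $[-c/P,c/P]$.

Take $g_\lambda=\psi_\lambda b$, so that $\hat g_\lambda=\varphi_\lambda*\hat b$. Items 1 and 3 follow. Item 1 gives $\hat g_\lambda(0)\ge c/\lambda$, and the bounds $|\hat g_\lambda|\le C/\lambda$, $|\hat g_\lambda'|\le C/\lambda^2$ in the strip. This proves item 2. ∎

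## 3. Some polynomials in the holonomy

A *positive function* is a nonnegative combination of characters of $G$-subrepresentations of the spaces $(\mathbf C^{n+1})^{\otimes d}$, $d\le\omega/3$. We write $f\preceq f'$ when $f'-f$ is positive. Let $h_d$ be the character of $\mathrm{Sym}^d\mathbf C^{n+1}$, so that
$$H_\gamma(z)=\det(1-z\gamma)^{-1}=\sum_d h_d(\gamma)z^d .$$
Put $\lambda_0=n^{1+\eta}L^2$, $D=\lceil\tau_{\lambda_0}\rceil$, $c_d=3^{-P}\lfloor3^P\varphi_{\lambda_0}(d)\rfloor$ and $q=\lfloor n/L\rfloor$. We define
$$T=(1+h_1^2)^q,\qquad \Phi_1=\sum_{d\le2n}h_d^2,\qquad \Phi=\sum_{j=0}^DF_j^2,\quad F_j=\sum_{d\ge0}c_{d+j}h_d .$$
Note that $\Phi_1$ has the same form as $\Phi$, with $(c_d)$ replaced by the indicator of $d=2n$.

Fourier inversion and (5) give $c_d\ge c/\lambda_0$ for $0\le d\le2n$. Moreover $(\mathbf C^{n+1})^{\otimes2q}$ has at least $q!$ independent invariants. Thus
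$$\Phi\succeq n^{-C}\Phi_1,\qquad \Phi_1\succeq1,\qquad T\succeq q!. \tag{6}$$
At the identity, $T\le e^{3n}$ and $\Phi\le n^C\binom{D+n+1}{n+1}^2$, so $T\Phi$ and $T\Phi_1$ are at most $n^{3\eta n}$.

We may evaluate $\Phi$ and $\Phi_1$ on the coefficients of any real power series. The shifts $F_j$ were included for the sake of the following lemma.

**Lemma 3.1.** *If a series is multiplied by a real series $R$, holomorphic and bounded by $n^C$ on $|z|\le1-1/D$, then $\Phi$ and $\Phi_1$ are multiplied by at most $n^{C'}$.*

*Proof.* The sum $F_j$ becomes $\sum_{k\le D}R_kF_{j+k}$, and $|R_k|\le Cn^C$ for $k\le D$. ∎

We write $f^\circ(\gamma)=f(\gamma^\circ)$. With $\zeta=2\cosh\ell-2$ we have
$$H_{\gamma^\circ}(z)=H_\gamma(z)\left(1-\frac{\zeta z}{(1-z)^2}\right),\qquad h_1^\circ=h_1-\zeta. \tag{7}$$
So for $f\in\{1,T,T\Phi_1,T\Phi\}$ we get
$$f^\circ\le n^Ce^{n\ell}f\ \text{ if }\ell\le1,\qquad f\le n^Cf^\circ\ \text{ if }\gamma\text{ is short}. \tag{8}$$

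## 4. The twisted trace formula

### 4.1. Spectral measures

Let $E$ be a finite-dimensional representation of $\Gamma$, with character $f$. Write the eigenvalues of the Laplacian of the associated flat bundle as $\rho^2+r_k^2$, with algebraic multiplicities, and set $\nu_f=\frac12\sum(\delta_{r_k}+\delta_{-r_k})$. Müller's formula [Mü] states that, for every even $g\in C_c^\infty(\mathbf R)$,
$$\int\hat g\,d\nu_f=f(1)\,\mathrm{vol}(M)\int_0^\infty\hat g(r)\beta(r)\,dr+\sum_{[\gamma]\ne1}w(\gamma)f(\gamma)g(\ell_\gamma). \tag{9}$$
Here $\beta(r)=\frac{2}{(4\pi)^{n/2}\Gamma(n/2)}\left|\frac{\Gamma(\rho+ir)}{\Gamma(ir)}\right|^2$, so that $\mathrm{vol}(\mathbf S^n)\beta(r)\le(C+Cr/n)^n$. We extend $\nu_f$ linearly in $f$.

If $f$ is positive, then $\nu_f$ is a positive measure carried by $|\mathrm{Im}\,r|\le\omega/2$. Indeed, for $E\subset(\mathbf C^{n+1})^{\otimes d}$ an eigensection lifts to an eigenfunction on $\mathbf H^n$ of size $O(e^{dR})$ at distance $R$. Taking spherical means gives $|\mathrm{Im}\,r|\le\rho+d$.

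Let $W=\sum_{\ell_\gamma\le1}w(\gamma)$. We need the crude bound
$$\nu_f\{|r|\le R\}\le f(1)(W+\upsilon)R^{Cn}\qquad(R\ge\omega). \tag{10}$$
To get it, apply (9) to $g(\ell)=b(R\ell)/\cosh(\omega\ell)$, as Odlyzko and Poitou do for discriminants. The function $\mathrm{Re}\,\hat g$ is nonnegative on the boundary of the strip, hence inside. It is at least $c/PR$ for $|r|\le R$. The identity term is estimated with $n+2$ derivatives of $g$.

Now let $f\in\{1,T,T\Phi_1,T\Phi\}$. By (7) we can write $f^\circ=\sum_{k\le2q+2}(-\zeta)^kf_k$, with $f_k$ positive, $f_0=f$ and $\sum4^kf_k(1)\le n^{3\eta n}$. Multiplying $g$ by $\zeta$ replaces $\hat g(r)$ by $\hat g(r+i)+\hat g(r-i)-2\hat g(r)$. Summing the formulas (9) for the pairs $(f_k,(-\zeta)^kg)$, we obtain a trace formula for $f^\circ$, with a signed measure $\nu^\circ$ in the strip. The total variation of $\nu^\circ$ obeys (10).

**Lemma 4.1.** *The measure $\nu^\circ$ is carried by $\mathbf R\cup i\mathbf R$. On $\mathbf R-\{0\}$ it is the image of $\nu_f$ under $r\mapsto\mathrm{Re}\,r$.*

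*Proof.* The function $f^\circ$ is a combination of characters of $\mathsf O(n-1)$ evaluated at $m$. So $\sum wf^\circ e^{-s\ell}$ is a combination of logarithmic derivatives of Selberg zeta functions. By [BO, Chapter 3], it extends meromorphically with all its poles on $\mathbf R\cup i\mathbf R$.

On the other hand, for $\mathrm{Re}\,s$ large, apply the trace formula to $e^{-s|\ell|}$ smoothly cut off near $0$. The spectral side extends meromorphically, with poles at the points $s=\pm ir$, where $r$ runs over the atoms of $\nu^\circ$. The identity term vanishes for $n$ odd and has only real poles for $n$ even. This proves the first assertion.

The second follows, because the terms with $k\ge1$ have zero image under $\mathrm{Re}$. ∎

### 4.2. Short geodesics count eigenvalues

From now on $\lambda=n^{4/3+21\eta}$. We set
$$\mathsf N(f)=\nu_f\{|\mathrm{Re}\,r|\le\lambda L^2\},\qquad \mathsf S(f)=\sum_{[\gamma]\ \mathrm{short}}w(\gamma)f^\circ(\gamma).$$
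The functional $\mathsf N$ is nondecreasing for $\preceq$, and $\mathsf N(1)\ge|X|$.

**Proposition 4.2.** *For $f\in\{1,T,T\Phi_1,T\Phi\}$ we have*
$$n^{-C}\mathsf N(f)\le\mathsf S(f)\le n^C\mathsf N(f),\qquad \sum_{\ell_\gamma\le1}wf^\circ e^{-2\omega\ell}\le n^C\mathsf S(f).$$

*Proof.* All the transforms used below are concentrated in $|\mathrm{Re}\,r|\le\lambda L^6$. By (H), the identity terms are therefore at most $n^{(1/3+25\eta)n}\upsilon\le e^{-2n}|X|$. By (10), the tails described in Lemma 2.1(3) contribute at most $e^{-P/2}(W+\upsilon)$.

*Step 1.* For $0\le u\le1$, apply (9) to $g_\lambda(\ell-u)+g_\lambda(\ell+u)$. As $f\ge0$ on $\Gamma$, we get
$$\sum_{|\ell_\gamma-u|\le c/\lambda}wf\ \le\ Ce^{\omega u}\mathsf N(f) \tag{11}$$
up to the errors above. Taking $f=1$ and summing over $u$ gives $W\le e^{2\omega}\mathsf N(1)$. So all the errors are $O(e^{-n}\mathsf N(1))$, as is the contribution of the term $e^{-2P}$ in Lemma 2.1(1). Since $\mathsf N(f)\ge n^{-C}\mathsf N(1)$ by (6), they can be absorbed, and we omit them.

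*Step 2.* Let $Y=\sum_{\ell_\gamma\le1}wfe^{-\lambda\ell}$. For $\lambda L^2\le R\le\lambda L^5$, apply the formula for $f^\circ$ to $g_\lambda(\ell)\cos(R\ell)$. The imaginary axis lies in the tails. On the real axis, both $\nu^\circ$ and the transform are nonnegative. The geometric side is at most $n^CY$ by (8). Summing over windows of width $c\lambda$ and using Lemma 4.1, we find
$$\nu_f\{\lambda L^2\le|\mathrm{Re}\,r|\le\lambda L^5\}\le n^CY .$$
Formula (9) applied to $g_{\lambda L^3}$ now gives $\mathsf N(f)\le n^CY$.

*Step 3.* By (11), the geodesics which are not short contribute at most $\exp(-n^{\eta}/3)\mathsf N(f)$ to $Y$. Hence $\mathsf N(f)\le n^C\mathsf S(f)$ by (8). The other inequalities follow from (11) and (8). ∎

# Part 2. Places with a large heat trace

In this part $f=T\Phi$.

## 5. A unitary model

Let $G$ act unitarily on $L^2(\mathbf R^{n+1})$. Denote by $\tilde h_d(g)$ the trace of the compression of $g$ to the Hermite functions of degree $d$. Mehler's formula gives
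$$\sum_d\tilde h_d(g)z^d=\det S_g(z)^{-1/2},\qquad S_g(z)=(1+z^2)\frac{1+g^Tg}2-z(g+g^T).$$
Let $\Psi\ge0$ be obtained from $f$ by replacing each $h_d$ with $\tilde h_d$.

The coefficients of $9^Pf$ are nonnegative integers. Taking sums and tensor products, we get a unitary representation $\pi$ and an $\mathsf{SO}(n)$-invariant projection $\Pi$, of rank at most $e^{3P}$, such that
$$\Psi(g)=9^{-P}\,\mathrm{tr}(\Pi\pi(g)).$$
For $y=g_y o\in\mathbf H^n$ we put $\Pi(y)=\pi(g_y)\Pi\pi(g_y)^{-1}$ and $\Psi(y,\gamma)=\Psi(g_y^{-1}\gamma g_y)$.

**Lemma 5.1.** *If $\gamma\ne1$ and $d=d(y,\gamma y)\le1$, then $\Psi(y,\gamma)$ and $f^\circ(\gamma)$ agree up to a factor $n^Ce^{Cnd^2}$.*

*Proof.* Up to conjugation in $\mathsf{SO}(n)$, the matrix $g=g_y^{-1}\gamma g_y$ is obtained from $\gamma^\circ$ by multiplying by three boosts. So $g-\gamma^\circ$ has rank at most $6$, and $S_g-S_{\gamma^\circ}$ has bounded rank and bounded norm.

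The symmetric matrices $(1+g^Tg)\pm(g+g^T)$ are nonnegative. Hence $\|S_g(z)^{-1}\|\le C(1-|z|)^{-2}$, and likewise for $\gamma^\circ$. So the two determinants agree up to a factor $n^C$ on $|z|\le1-1/D$. Since $\det S_{\gamma^\circ}^{-1/2}=H_{\gamma^\circ}$, Lemma 3.1 deals with the factor $\Phi$.

Writing $g$ as a rotation times a boost of length $d$, we find $\tilde h_1(g)\cosh d=\mathrm{tr}\,\gamma^\circ+O(d^2)$. This deals with the factor $T$. ∎

Let $\mathcal H$ be the space of $L^2$ sections of the flat Hilbert bundle over $M$ defined by $\pi|_\Gamma$, and let $\Delta$ be its Laplacian. The measure
$$\mu_s=\sum_{\gamma\in\Gamma}p_s(y,\gamma y)\Psi(y,\gamma)\,dy$$
is the trace density of $9^{-P}\Pi e^{-s\Delta}\Pi$. In particular it is nonincreasing in $s$.

**Lemma 5.2.** *We have $\mu_{t'}(M)+|X|\le e^Q\mathsf S(f)$.*

*Proof.* By (2) and (H), the identity contributes at most $f(1)\upsilon(C/nt')^{n/2}\le|X|$. By (1) and (2), so do the terms with $d>1$.

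For $d\le1$, (2) gives $p_{t'}(d)e^{Cnd^2}\le e^{C'n^2t'}p_{t''}(d)$ with $t''=t'(1+C'nt')$. By Lemma 5.1 and (4), these terms contribute at most
$$e^{Cn^2t'}\sum_{\ell_\gamma\le1}wf^\circ e^{-\ell^2/5t'}\ \le\ e^{C\omega^2t'}\sum_{\ell_\gamma\le1}wf^\circ e^{-2\omega\ell}.$$
We conclude by Proposition 4.2, since $\omega^2t'\le n^{1/3}$. ∎

## 6. Products of eigenfunctions

Fix $x\in M$, together with a lift. Let $\mathcal H_\Lambda$ be the spectral subspace $\Delta\le\Lambda^2$. We denote by $\mathsf n_1(x,\Lambda)$ the trace on $\mathcal H_\Lambda$ of the quadratic form
$$F\longmapsto\int_{B_M(x,6)}|\Pi F|^2 .$$
We denote by $\mathsf n_0(x,\Lambda)$ the same quantity for the trivial line bundle.

**Proposition 6.1.** *Let $P\le\Lambda\le n^2$, and assume $\mathsf n_0(x,\Lambda)\ge n$. There is a space of sections $u=\Pi u$, supported in $B_M(x,\frac14)$ and satisfying $\|\nabla u\|_2\le n^{0.6\eta}\Lambda\|u\|_2$, whose dimension is at least*
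$$\mathsf n_0(x,\Lambda)^c\,\big(\mathsf n_1(x,\Lambda)-e^{-\Lambda}\big).$$

### 6.1. Analytic sections

Let $c_0<1$ be a small absolute constant, and $r_0=c_0/10$. Let $u$ be a map from $\mathbf H^n$ to a Hilbert space. We write $\|u\|_{\mathrm{an}}\le1$ if, along every unit speed geodesic starting in $B(x,8)$, it extends holomorphically to $|z|\le c_0$ with modulus at most $1$. This norm is submultiplicative, and $\||u|^2\|_{\mathrm{an}}\le\|u\|_{\mathrm{an}}^2$. Proportions of a ball refer to Lebesgue measure in the Klein model centred at its centre.

**Lemma 6.2.** *Let $\|u\|_{\mathrm{an}}\le1$, $y\in B(x,r_0)$, $r\le r_0$, $b\ge1$ and $A>0$.*

*(a) If $|u|\le e^{-A}$ on a proportion $n^{-4}$ of $B(y,r)$, then $|u|\le e^{-cA/L}$ on $B(y,r)$.*

*(b) If $|u|\le e^{-A}$ on $B(y,r^b)$, then $|u|\le e^{-cA/b}$ on $B(y,r)$, and on $B(x,6)$ when $r=r_0$.*

*(c) If $|u|\ge e^{-A}$ at one point of a diameter of $B(y,r)$, then $|u|\ge e^{-CA}$ on three quarters of that diameter.*

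*Proof.* Apply the two-constants theorem along geodesics. A subset of measure $\varepsilon\le1$ of $[-1,1]$ has harmonic measure at least $c/\log(2/\varepsilon)$ in the disc of radius $3$, seen from any point of $[-1,1]$. For (a), polar coordinates show that each point of the ball lies on a segment meeting the given set in a proportion at least $n^{-5}$. To reach $B(x,6)$ in (b), use a bounded chain of discs. ∎

**Lemma 6.3.** *Put $A=\Lambda L^3$. There is a Hilbert space $V_1$ of equivariant maps $u=\Pi u$ such that $\mathsf n_1-e^{-\Lambda}\le\dim V_1\le e^{2A}$ and*
$$\|u\|_{\mathrm{an}}\le\|u\|\le e^{A}\sup_{B(x,6)}|u|\qquad(u\in V_1).$$
*There is a space $V_0$ of invariant functions with the same properties relative to $\mathsf n_0$.*

*Proof.* On $j$-tensors, the rough Laplacian differs from the Casimir operator of $G$ by that of $\mathsf{SO}(n)$, which is at most $j(j+n)$. So $F\in\mathcal H_\Lambda$ satisfies
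$$\|\nabla^{j+1}F\|_2^2\le(\Lambda^2+j(j+n))\|\nabla^jF\|_2^2.$$
Taylor's formula along rays bounds any tensor at a point by $n^{Cn}$ times the $L^2$ norms of its derivatives of order at most $n$ on the unit ball.

Let $v=\mathrm{vol}\,B_M(x,6)$. The map $B(x,10)\to M$ has multiplicity at most $e^{Cn}/v$: if one point has $k$ preimages, then every point of $B_M(x,6)$ has $k$ preimages in $B(x,26)$. Thus on $B(x,9)$
$$|\nabla^jF|\le v^{-1/2}n^{Cn}(3\Lambda+j)^{j+n}\|F\|_2 . \tag{12}$$

The generator $\xi$ of a boost acts on each factor $L^2(\mathbf R^{n+1})$ by a quadratic expression in two creation and two annihilation operators. So $\|\pi(\xi)^j\Pi\|\le(C(\Lambda+j))^j$. Summing the Taylor series, we get
$$\|\Pi F\|_{\mathrm{an}}\le\|F\|,\qquad\text{where}\quad\|F\|=e^{C\Lambda L}v^{-1/2}\|F\|_2 .$$
In particular $\mathsf n_1\le e^{C\Lambda L}$, because $\Pi$ has rank at most $e^{3\Lambda}$.

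Let $V_1$ be the image under $\Pi$ of the span of the eigenvectors of our quadratic form with eigenvalue greater than $e^{-A}$, with the norm $\|\cdot\|$. It remains to bound the trace on the orthogonal complement. There $|\Pi F|\le e^{-A/2}\|F\|$ on half of $B(x,r_0)$. By Lemma 6.2, $|\Pi F|\le e^{-cA/L}\|F\|$ on $B(x,6)$. So this trace is at most $e^{C\Lambda L-2cA/L}\le e^{-\Lambda}$. ∎

### 6.2. Proof of Proposition 6.1

We may assume $V_1\neq0$. Put $b=\lceil n^{\eta/2}\rceil$, $A'=bL^2A$ and $r_i=r_0^{b^i}$. Let $I\le C$ be the first index such that $r_I\le e^{-2A'}$. By Lemma 6.2, a unit vector $u$ of $V_0$ or $V_1$ satisfies
$$|u(y)|\ge e^{-CLA}\quad\text{outside a proportion }n^{-4}\text{ of }B(x,r_0). \tag{13}$$

*Choice of a scale.* For $y\in B(x,r_0)$, John's theorem gives a Hilbert seminorm on $V_1$ with
$$|u|_{y,i}\le\sup_{B(y,r_i)}|u|\le e^A|u|_{y,i}.$$
Let $\varrho_y(i)$ be the number of its singular values that are at least $e^{-A'}$. Lemma 6.2(b) gives $\varrho_y(0)=\dim V_1$. By (13), for most $y$ all the $\varrho_y(i)$ are positive.

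Set $\varrho_y(I+1)=\dim V_1/\dim V_0$ and $\mathsf g=(\dim V_0)^{1/(I+1)}$. For each such $y$, some $i\le I$ satisfies $\varrho_y(i)\ge\mathsf g\,\varrho_y(i+1)$. By the pigeonhole principle there are $i$, $\varrho$, and a set $Y\subset B(x,r_0)$ of proportion at least $n^{-3}$, such that
$$\varrho_y(i+1)\le2\varrho,\qquad\varrho_y(i)\ge\mathsf g\varrho\qquad(y\in Y).$$

*Peak functions.* Choose $k=\lceil\dim V_1/2\varrho\rceil\le e^{2A}$ independent random points $y_\alpha\in Y$, and put $B_\alpha=B(y_\alpha,r_i)$. For each $\alpha$ there is a unit vector $u_\alpha$, depending only on the other points, such that
$$|u_\alpha|\le e^{-cA'/b}\quad\text{on }B_\beta\qquad(\beta\ne\alpha).$$
Indeed, if $i<I$, it takes fewer than $\dim V_1$ linear conditions on $u_\alpha\in V_1$ to ensure $|u_\alpha|\le e^{A-A'}$ on the balls $B(y_\beta,r_{i+1})$, and we apply Lemma 6.2(b). If $i=I$, then $k-1<\dim V_0$, and we take $u_\alpha\in V_0$ vanishing at the $y_\beta$.

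By (13), we can choose the points so that $|u_\alpha(y_\alpha)|\ge e^{-CLA}$ for at least half of the indices. We keep only these. For a large integer constant $C'$, the invariant function $\phi_\alpha=|u_\alpha|^{2C'b}$ is at least $e^{-A'}$ at $y_\alpha$, and at most $e^{-2cC'A'}$ on the other balls.

*Products.* Let $U_\alpha\subset V_1$ be a subspace of dimension $\varrho_{y_\alpha}(i)$ on which $\sup_{B_\alpha}|u|\ge e^{-A'}\|u\|$. Consider $u=\sum\phi_\beta s_\beta$ with $s_\beta\in U_\beta$, and let $\alpha$ maximize $\|s_\alpha\|$. Apply Lemma 6.2(c) to $\phi_\alpha$ and to $s_\alpha$, on the diameter of $B_\alpha$ where $|s_\alpha|$ reaches its maximum. We get
$$\sup_{B_\alpha}|u|\ \ge\ (e^{-CA'}-ke^{-2cC'A'})\|s_\alpha\|\ \ge\ \tfrac12e^{-CA'}\|s_\alpha\|,$$
where $c,C$ do not depend on $C'$. So the sum $U=\sum\phi_\alpha U_\alpha$ is direct, $\dim U\ge\frac14\mathsf g\dim V_1$, and $\sup_{B(x,1)}|u|\ge e^{-CA'}\|u\|_{\mathrm{an}}$ on $U$.

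*Cutting off.* Let $u\in U$ with $\|u\|_{\mathrm{an}}=1$, and put $\alpha_0=L^3A'$. By Lemma 6.2, $|u|\ge e^{-CL^2A'}$ on half of $B(x,1/n)$. We use normal coordinates $y$ at $x$, and a cutoff $\chi_0$ equal to $1$ for $|y|\le c_0/8$ and to $0$ for $|y|\ge c_0/4$. Then $\chi_0ue^{-\alpha_0|y|^2}$ has Euclidean $L^2$ norm at least $e^{-o(\alpha_0)}$.

The homogeneous terms of the Taylor series of $u$ are bounded by $(|y|/c_0)^j$. Let $u_J$ be the Taylor polynomial of degree $J=\lfloor c_0^2\alpha_0/2\rfloor$. Then $(\chi_0u-u_J)e^{-\alpha_0|y|^2}$ has $H^1$ norm $O(e^{-c\alpha_0})$. Moreover $u_Je^{-\alpha_0|y|^2}$ is a sum of Hermite functions of degree at most $J$, so its Rayleigh quotient is at most $2\alpha_0(2J+n)$.

Setting $\chi=\chi_0e^{-\alpha_0|y|^2}(|y|/\sinh|y|)^{\rho}$ to account for the volume element, we obtain
$$\int_{\mathbf H^n}\chi^2|\nabla u|^2+|\nabla\chi|^2|u|^2\ \le\ C\alpha_0^2\int_{\mathbf H^n}\chi^2|u|^2 .$$
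Let $\bar\chi=(\sum_\gamma\chi^2\circ\gamma)^{1/2}$, so that $|\nabla\bar\chi|^2\le\sum_\gamma|\nabla\chi|^2\circ\gamma$. Unfolding shows that the sections $\bar\chi u$ have Rayleigh quotient at most $C\alpha_0^2$ on $M$. As $\alpha_0=L^8b\Lambda$, the space $\bar\chi U$ is the one we wanted. ∎

### 6.3. Rarity

Let $p^M$ be the heat kernel of $M$. We define the *local heat trace*
$$\mathsf B(y)=\int_{B_M(y,5)}p^M_t(z,z)\,dz .$$

**Corollary 6.4.** *There is $c_1>0$ such that, for every $k\ge Q$,*
$$\mu_t\{\mathsf B\ge e^k\}\le e^{Q-c_1k}\,\mathsf S(f).$$

*Proof.* Put $\Lambda_k=\sqrt{k/t}$, and call $x\in X$ *$k$-rich* if $\mathsf n_0(x,\Lambda_k)\ge e^{k/4}$. By (12), $\mathsf n_0(x,\Lambda)\le\Lambda^{Cn}$, so this forces $k\le CnL$. In particular $P\le\Lambda_k\le n^2$ and $k\le\Lambda_k$.

If $\mathsf B(y)\ge e^k$ and $d(x,y)\le\frac12$, a dyadic decomposition of the spectrum shows that $x$ is $2^jk$-rich for some $j\ge0$. So it suffices to bound the $\mu_t$-measure of the union of the balls $B(x,\frac12)$ with $x$ $k$-rich.

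The spectrum above $\Lambda_k^2$ contributes at most $e^{-k/2}\mu_{t/2}(M)$. The rest contributes at most $9^{-P}\sum_x\mathsf n_1(x,\Lambda_k)$. The spaces given by Proposition 6.1 have disjoint supports, so Jensen's inequality gives
$$9^P\mu_{t'}(M)\ \ge\ \exp\big(ck/4-t'n^{1.2\eta}\Lambda_k^2\big)\sum_{x\ k\text{-rich}}\big(\mathsf n_1(x,\Lambda_k)-e^{-k}\big).$$
Since $t'n^{1.2\eta}\Lambda_k^2=n^{-0.8\eta}k$, Lemma 5.2 concludes. ∎

# Part 3. Tubes around short geodesics

## 7. The holonomy of an ordinary geodesic

Let $\gamma$ be short. Let $\vartheta$ be the probability measure on $Z\backslash\mathbf H^n$ proportional to $\exp(-\sum a_j^2v_j^2/4t)\,d\tau\,dv$, and let $E=\{\sum a_j^2v_j^2\le12nt\}$.

**Definition.** We say that $\gamma$ is *exceptional* if $\vartheta(E\cap\{\mathsf B\ge e^k\})\ge e^{-c_1k/2}$ for some integer $k\ge C_1Q$, where $C_1$ is a large constant. Otherwise $\gamma$ is *ordinary*.

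By (2), (3) and Lemma 5.1, the contribution of $[\gamma]$ to $\mu_t$ dominates the image of $e^{-Q}w(\gamma)(T\Phi)^\circ(\gamma)\,\vartheta|_E$. Summing Corollary 6.4 over $k$, we get:

**Lemma 7.1.** *The exceptional classes carry at most half of $\mathsf S(T\Phi)$.*

The aim of this section is the following bound.

**Proposition 7.2.** *If $\gamma$ is ordinary, then $\Phi^\circ(\gamma)\le e^{QL}$.*

### 7.1. The contribution of a cyclic group

For $\delta\in Z$ and $\sigma>0$ we set
$$U_\delta(\sigma)=\sum_j\log\sqrt{a_j(\delta)^2+\sigma^2}.$$
We say that $\sigma$ is *admissible for $\delta$ at time $t_1$* if $t_1\sum_j(a_j(\delta)^2+\sigma^2)^{-1}\le\frac1{16}$. Unless otherwise stated the time is $t$. The value $\sigma_1=6\sqrt{nt}$ is admissible for every $\delta$.

For $z\in\mathbf H^n$ let $Z(z,u)=\{\delta\in Z\ ;\ d(z,\delta z)\le u\}$ and $\mathsf m(z)=|Z(z,6)|$.

**Lemma 7.3.** *Let $d(z,z_0)\le1$, $u\le1$ and $t\le t_1\le1/n$. If $\sigma$ is admissible at time $t_1$ for all the elements of $\Sigma\subset Z(z,u)-\{1\}$, then*
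$$\mathsf B(z_0)\ \ge\ \mathsf m(z)^{-1}\exp(-Cn^2t_1-Cu^2/t_1)\sum_{\delta\in\Sigma}e^{-U_\delta(\sigma)}.$$

*Proof.* Two pairs $(z',\delta)\in B(z,3)\times(Z-\{1\})$ that define the same loop in $M$ differ by an element preserving the axis, hence by an element of $Z(z,6)$. The heat kernel of $M$ decreases with time on the diagonal. So
$$\mathsf m(z)\,\mathsf B(z_0)\ge\sum_{\delta\in\Sigma}\int_{B(z,3)}p_{t_1}(z',\delta z')\,dz'.$$
Write $z=(\tau,v)$. The ball contains the points $(\tau',sv+\xi)$ with $|\tau'-\tau|\le1/(3\cosh r)$, $s\in[1,2]$ and $|\xi|\le1$. A given vector $sv+\xi$ comes from a set of values of $s$ of length at most $C/\cosh r$. So each integral is at least $c$ times the mean over $s$ of the integral in $\xi$.

We restrict $\xi$ to the symmetric set $\{|\xi|\le1,\ \sum a_j^2\xi_j^2\le8nt_1\}$, and use (2) and (3). By symmetry, the term linear in $\xi$ in the exponent can only increase the integral. By admissibility, this set has probability at least $\frac12$ for the Gaussian law of variances $2t_1/(a_j^2+\sigma^2)$. The lemma follows. ∎

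Suppose that $v$ is supported on blocks of total dimension $k$. By (3), bounded displacements at $z$ are comparable to distances in a flat cylinder of dimension at most $k/2+1$, with one circle for each plane. A covering argument gives
$$\mathsf m(z)\le(C/u)^{k/2+1}\,|Z(z,u)|\qquad(u\le1). \tag{14}$$

**Lemma 7.4.** *Let $\Omega\subset Z$ be finite with $|\Omega|\ge2$, and let $\delta$ be the quotient of a random pair of distinct elements of $\Omega$. Assume that $\sigma$ and the lengths of all these quotients are at most $s$, where $1/n\le s\le1/10$.*

*(a) For each $j$, the mean of $\log\sqrt{a_j(\delta)^2+\sigma^2}$ is at most $C(s+L/|\Omega|)$.*

*(b) If $1\le p\le n/L^3$ is an integer and $|\Omega|\ge n^{2p+6}$, the mean of $e^{-U_\delta(\sigma)}$ is at least $\exp(c\sqrt{np}-ns)$.*

*Proof.* We have $\sqrt{a_j^2+\sigma^2}\le e^s|1-e^{-2s+i\theta_j}|$. Let $\mathbf E$ be the mean over all pairs, equal ones included. Every character of $Z$ has nonnegative mean. Expanding the logarithm gives $\mathbf E\log|1-e^{-2s+i\theta_j}|\le0$. Removing the equal pairs gives (a).

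For (b), let $Y=\mathrm{tr}\,m(\delta)$ and $u=-\log\det(1-e^{-2s}m(\delta))$. Put $M_0=\mathbf EY^{2p}$ and $x^2=\mathbf EY^{2p+2}/M_0$. Keeping only products of $p$ distinct pairs of conjugate eigenvalues, we find
$$x^2\ge M_0^{1/p}\ge\Big(\tbinom{\lfloor\rho\rfloor}p(2p)!\Big)^{1/p}\ge cnp .$$
The function $R=Y^{2p}(Y+x)^2$ is nonnegative. Both $R$ and $u-e^{-2s}Y$ are nonnegative combinations of characters. Hence
$$\mathbf E(Ru)\ge e^{-2s}\mathbf E(RY)\ge\tfrac32x^3M_0,\qquad \mathbf ER\le4x^2M_0 .$$
The equal pairs contribute at most $1$ to $\mathbf E(Ru)$, and the pairs with $u\le x/4$ at most $x^3M_0$. As $Ru\le n^{2p+4}$, a proportion at least $n^{-2p-4}$ of the distinct pairs has $u>x/4$. Finally $pL=o(\sqrt{np})$. ∎

### 7.2. Distribution of the angles

Let $\gamma$ be ordinary. Put $K=n^{2/3+5\eta}$ and $\sigma_2=n^{-1/2-15\eta}$. We distinguish two cases:

- *Case 1:* at least $K$ of the $a_j$ are at most $\sigma_1$. We set $\sigma=\sigma_1$.
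- *Case 2:* otherwise. We set $\sigma=\sigma_2$.

In both cases $\sigma$ is admissible for $\gamma$. Let $\mathcal I=\{j\ ;\ a_j\le\sigma\}$, $k=|\mathcal I|$ and $\kappa=k+Q$.

**Lemma 7.5.** *We have $U_\gamma(\sigma)\ge-C\kappa$, and for every $\theta\ge0$*
$$\#\{j\ ;\ |\theta_j|\le\theta\}\le C(\kappa+n^{1+\eta}\theta). \tag{15}$$

*Proof. Two points of the tube.* Consider the points of $E$ such that $\sum_{j\notin\mathcal I}v_j^2\le1$, and such that on each block of $\mathcal I$ the norm of $v$ lies between $\sqrt t/a_j$ and $2\sqrt t/a_j$. By admissibility and Markov's inequality, they have $\vartheta$-measure at least $e^{-Ck}/2$. As $\gamma$ is ordinary, one of them, say $x_0$, satisfies
$$\mathsf B(x_0)\le e^{C\kappa}.$$
If we multiply the prescribed norms by $n^{-5}$, the measure is at least $n^{-Ck}/2$. We get in the same way a point $y_0$ with
$$\mathsf B(y_0)\le e^{C\kappa L}.$$
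Let $x,y$ be obtained from $x_0,y_0$ by setting $v_j=0$ for $j\notin\mathcal I$. Lemma 7.3 and (14) apply to them. We shall use freely that $n^2t\le Q$ and $\ell^2\le t$.

*We have $k\le n^{0.95}$.* Suppose not, so that we are in Case 1. Put $J=n^{0.1}$, $t_1=J^2t$, $\sigma'=J\sigma_1$ and $u=CJ\sqrt{kt}$. Then $cn^{-0.025}\sigma'\le u\le C\sigma'$ and $\sigma'\le n^{-0.23}$. The set $\Omega=Z(x,u)$ contains the powers $\gamma^i$ with $|i|\le J$.

If $\delta$ is a quotient of two elements of $\Omega$, then (3) gives $\sum_{j\in\mathcal I}a_j(\delta)^2\le Ck\sigma'^2$. So the indices in $\mathcal I$ contribute at most $k\log(C\sigma')$ to $U_\delta(\sigma')$. By Lemma 7.4(a), the others contribute at most $Cn^{0.9}L$ on average. Lemma 7.3, (14) and Jensen's inequality give
$$\mathsf B(x_0)\ge e^{-Ck}\,u^{k/2+1}\sigma'^{-k}\ge n^{k/20}.$$
This contradicts $\mathsf B(x_0)\le e^{C\kappa}$.

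*The multiplicities.* Let $\Omega=Z(y,n^{-3})$. If $p$ satisfies the hypotheses of Lemma 7.4(b), then Lemma 7.3 with $\sigma_1$, together with (14), gives
$$c\sqrt{np}\le C(\kappa L+n\sigma_1).$$
Since $\kappa\le2n^{0.95}$ and $n\sigma_1\le n^{2/3}$, this forces $p\le\kappa/L$. Therefore $|\Omega|\le e^{C\kappa}$, and $\mathsf m(y)\le e^{C\kappa L}$ by (14).

Divide $Z(x,6)$ into $n^5$ classes according to the signed translation length. By (3), the quotient of two elements of the same class moves $y$ by at most $Cn^{-5}$. So $\mathsf m(x)\le n^5|\Omega|\le e^{C\kappa}$. Lemma 7.3 at $x$, with $\Sigma=\{\gamma\}$, now gives $U_\gamma(\sigma)\ge-C\kappa$.

*The angles.* Let $i_0\ge1$ and $J\ge2$ be integers with $i_0J\le n$. Let $\sigma'\in\{\sigma_1,\sigma_2\}$ be admissible for the elements $\delta=\gamma^{ii_0}$, $0<|i|<J$. These satisfy $d(y,\delta y)^2\le C(i_0J\ell)^2+t$. By Lemma 7.3 at $y$,
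$$U_\delta(\sigma')\ge-C\kappa L-C(i_0J\ell)^2/t .$$
We average over the distinct pairs of $\Omega=\{\gamma^{ii_0}\ ;\ 0\le i<J\}$. An index with $|\theta_j(\gamma^{i_0})|\le n^{-\eta}/J$ contributes at most $C-\eta L$. The other indices are estimated by Lemma 7.4(a), with $s=\sigma'+i_0J\ell$. Since $ni_0J\ell\le n^2t+(i_0J\ell)^2/t$, we obtain
$$\#\{j\ ;\ |\theta_j(\gamma^{i_0})|\le n^{-\eta}/J\}\le C\left(\kappa+n\sigma'+\frac nJ+\frac{(i_0J\ell)^2}t\right). \tag{16}$$

Take first $\sigma'=\sigma_1$, $J\le n/K$ and $i_0\le n/Q$. Then $n\sigma_1\le K$ and $(i_0J\ell)^2/t\le n^{2/3-8\eta}$, so the right side of (16) is at most $C(\kappa+n/J)$. In Case 1 we have $\kappa\ge K$, and this proves (15).

In Case 2 it shows that, for $i_0\le n/Q$, at most $CK$ angles of $\gamma^{i_0}$ are smaller than $K/n^{1+\eta}$. Now
$$tK/\sigma_2^2=n^{-5\eta},\qquad tn\,(n^{1+\eta}/K)^2=n^{-48\eta}.$$
So $\sigma_2$ is admissible for all these powers. We apply (16) again, with $\sigma'=\sigma_2$, $i_0=1$ and $J\le n/Q$. This time $n\sigma_2\le Q$ and $(J\ell)^2/t\le n^{2\eta}$, and (15) follows. ∎

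### 7.3. Proof of Proposition 7.2

Write $H=H_{\gamma^\circ}$ and $s=\kappa/D$. In both cases $s\ge n^\eta\sigma$. We have $e^s|1-e^{-s+i\theta_j}|^2\ge a_j^2+s^2/2$. Comparing with $U_\gamma(\sigma)$, we gain a factor $s/2\sigma$ for each $j\in\mathcal I$. Hence
$$\log H(e^{-s})\le\tfrac12ns+CL-U_\gamma(\sigma)-k\log\frac s{2\sigma}\le C\kappa-\tfrac12\eta kL .$$

Let $|\theta|\le\pi$ and $\varrho=s+|\theta|$. When we pass from $e^{-s}$ to $e^{-s+i\theta}$, a factor of $H$ with $|\theta_j|\le2\varrho$ is multiplied by at most $C\varrho/s$. Any other factor is multiplied by at most $1+C\varrho/|\theta_j|$. By (15),
$$\log\frac{|H(e^{-s+i\theta})|}{H(e^{-s})}\le C\kappa\log\frac{C\varrho}s+Cn^{1+\eta}L\varrho\le C\kappa\log L+\lambda_0|\theta| .$$
The last step uses $\lambda_0=n^{1+\eta}L^2$ and $\kappa/\lambda_0\asymp sL$.

The rounding of the coefficients $c_d$ changes $F_j(\gamma^\circ)$ by at most $1$. Up to this error, Fourier inversion and a shift of contour give
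$$F_j(\gamma^\circ)=\frac1{2\pi}\int_{\mathbf R}\psi_{\lambda_0}(\theta+is)\,e^{ij(\theta+is)}H(e^{-s+i\theta})\,d\theta .$$
By (5), this is at most $\exp(Ds+C\kappa\log L-\frac12\eta kL)$ in modulus. The terms proportional to $k$ have a negative sum, so $|F_j(\gamma^\circ)|\le\exp(CQ\log L)$. Hence $\Phi^\circ(\gamma)\le e^{QL}$. ∎

## 8. Proofs of the theorems

### 8.1. Proof of Theorem 1.3

Lemma 7.1 and Proposition 7.2 give $\mathsf S(T\Phi)\le2e^{QL}\mathsf S(T)$. By (6), Proposition 4.2 and the monotonicity of $\mathsf N$, we deduce
$$\mathsf S(T\Phi_1)\le n^C\mathsf S(T\Phi)\le e^{2QL}\mathsf S(T). \tag{17}$$

In the same way $\mathsf S(T)\ge n^{-C}q!\,\mathsf S(1)$. The classes with $(\mathrm{tr}\,\gamma^\circ)^2\le q/10$ contribute at most $(1+q/10)^q\,\mathsf S(1)$ to $\mathsf S(T)$. So the other classes carry at least half of $\mathsf S(T)$.

By the Borel–Carathéodory inequality applied to $\log H_{\gamma^\circ}$, the maximum of $|H_{\gamma^\circ}|$ on $|z|=\frac14$ is at least $\exp(|\mathrm{tr}\,\gamma^\circ|/8)$. The terms of degree greater than $2n$ contribute at most $1$, because $|H_{\gamma^\circ}|\le2^{n+1}$ on $|z|=\frac12$. Thus $\Phi_1^\circ\ge e^{c\sqrt q}$ on those other classes, and
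$$\mathsf S(T\Phi_1)\ge\tfrac12e^{c\sqrt q}\,\mathsf S(T).$$
As $\mathsf S(T)>0$ and $QL=o(\sqrt q)$, this contradicts (17). So (H) is false. ∎

### 8.2. Proofs of Theorems 1.1 and 1.2

The noncompact case of Theorem 1.1 is contained in [Ge1], so let $M$ be closed. Passing to the orientation cover, we see that Theorem 1.3 holds without orientability up to a factor $2$.

By (3), the volume of $\{z\ ;\ d(z,\gamma z)\le2\varepsilon\}/Z$ is proportional to $(\sinh^2\varepsilon-\sinh^2(\ell/2))_+^{\rho}$. For $\varepsilon\le\frac12$ it is therefore at most $(C\varepsilon)^{n-1}$ times its value at $\varepsilon=\frac12$. Summing over the conjugacy classes and using (1), we find
$$\mathrm{vol}\{\mathrm{inj}<\varepsilon\}\le(C\varepsilon)^{n-1}|X|\,\mathrm{vol}(\mathbf S^n)\le(C\varepsilon)^{n-1}n^{(1/3+30\eta)n}\,\mathrm{vol}(M).$$
For $\varepsilon=n^{-1/3-31\eta}$ this is at most $2^{-n}\mathrm{vol}(M)$. Since $\eta$ is arbitrarily small, Theorem 1.1 follows.

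Finally $|X|\ge1$ and $\mathrm{vol}(\mathbf S^n)=n^{-n/2+o(n)}$, so Theorem 1.3 gives the volume bound of Theorem 1.2. By the theorem of Gromov and Thurston, $\|M\|=\mathrm{vol}(M)/v_n$, where $v_n\le\pi/(n-1)!$ is the maximal volume of a simplex of $\mathbf H^n$ ([Th, Chapter 6]). This gives the bound on $\|M\|$. ∎
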